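\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\HH}{\mathbb H}\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}\newcommand{\fb}{\mathfrak b}
\newcommand{\G}{\Gamma}\newcommand{\La}{\Lambda}\newcommand{\s}{\sigma}
\newcommand{\al}{\alpha}\newcommand{\ve}{\varepsilon}\newcommand{\om}{\omega}
\newcommand{\e}{{\bf e}}\newcommand{\SL}{{\rm SL}}\newcommand{\GL}{{\rm GL}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\dv}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\vol}{\operatorname{vol}}\newcommand{\Dth}{\mathcal D\theta}

\begin{document}
\title[Zeta values and modular embeddings]{Zeta values and the volumes of Fuchsian groups with a modular embedding}
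\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bainbridge expressed the Euler characteristics of the genus two Teichm\"uller curves through the value $\zeta_K(-1)$ of the zeta function of a real quadratic field~$K$. We show that this number governs every Fuchsian group $\G$ with a modular embedding over~$K$: if $\lambda_2$ is the Lyapunov exponent, then $(1-\lambda_2)\chi(\G)$ is an integer multiple of $\zeta_K(-1)/96$. A non-arithmetic group therefore has covolume at least a constant times $D^{3/2}$, where $D$ is the discriminant of~$K$, and this order of growth is optimal. The divisibility holds in fact for all algebraic curves on Hilbert modular surfaces.

Part~I proves a product formula for the constants attached to the cusps of such a curve. Part~II deduces the divisibility by Galois theory. In Part~III we answer a question of M\"oller and Zagier for fundamental discriminants, by finding the components of the Teichm\"uller curve $W_D$ with Hilbert modular forms alone.
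\end{abstract}
\maketitle

\part*{Introduction}

The covolume of an arithmetic Fuchsian group is a zeta value times elementary factors. One expects nothing of the kind from a non-arithmetic group. Yet Bainbridge~\cite{Ba} found that the genus two Teichm\"uller curve $W_D$, for $D$ the discriminant of a real quadratic field~$K$, has Euler characteristic $-9\,\zeta_K(-1)$. Related formulas hold for the Prym and gothic Teichm\"uller curves (\cite{Mo14},~\cite{MT}). Each of the proofs depends on the geometry of the family in question, or on an explicit modular form cutting it out, such as the product of theta derivatives of M\"oller and Zagier~\cite{MZ}. We will see that the zeta value has a more general source, namely the existence of a modular embedding.

Modular embeddings go back to Cohen and Wolfart~\cite{CW}, and we use the definition of~\cite[\S1]{MZ}. Let $\OO$ be the ring of integers of $K\subset\R$, let $\ve>1$ be the fundamental unit and $\s$ the Galois conjugation. A {\em modular embedding over~$K$} consists of a cofinite Fuchsian group~$\G$, contained in a subgroup of $\SL(2,K)$ commensurable with $\SL(2,\OO)$, and a holomorphic map $\varphi:\HH\to\HH$ with $\varphi\circ\gamma=\gamma^\s\circ\varphi$ for $\gamma\in\G$. Its {\em Lyapunov exponent} $\lambda_2\in(0,1]$ is the average factor by which $\varphi$ multiplies hyperbolic area. By the Schwarz lemma $\lambda_2=1$ only if $\varphi$ is a M\"obius transformation, and then $\G$ is arithmetic. We write $\chi(\G)$ for the orbifold Euler characteristic of $\HH/\G$.

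\medskip
{\bf Volumes.} No classification of modular embeddings is known. Our main result is a constraint that all of them obey.
\begin{itemize}
\item For every modular embedding over $K$,
$$(1-\lambda_2)\,\chi(\G)\ \in\ \tfrac1{96}\,\zeta_K(-1)\,\Z\qquad\text{(Theorem~\ref{thm:main}).}$$
\item If $\G$ is not arithmetic, then $|\chi(\G)|>D^{3/2}/34560$. The exponent $3/2$ is best possible (Corollary~\ref{cor:size}).
\end{itemize}
By~\cite{Mo06} both statements apply to all Teichm\"uller curves with quadratic trace field, in any genus. For $W_D$ one has $\lambda_2=1/3$, and the left-hand side is $-6\,\zeta_K(-1)$. The first statement is a special case of a theorem on arbitrary algebraic curves in a Hilbert modular surface: the two degrees of such a curve are congruent modulo $\zeta_K(-1)$, up to a bounded denominator (Theorem~\ref{thm:div}).

\medskip
{\bf A product formula.} At a cusp $c$ of $\G$ the function $\varphi$ has a Fourier expansion. Exponentiating its constant term gives a number $S_c\in\C^*$. Numbers of this kind are the origin of the transcendental scaling constants in~\cite{MZ}. They are in general not units, but their product is.
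\begin{itemize}
\item The product of the $S_c$, over the cusps of $\G$ above a given cusp of the Hilbert modular surface, is a root of unity times
$$\ve^{\,r},\qquad r=(1-\lambda_2)\,|\chi(\G)|\,/\,\zeta_K(-1)\qquad\text{(Corollary~\ref{cor:cusps}).}$$
\end{itemize}
This explains the divisibility. Up to sign, the product is defined over the same field as the rational divisor class of the curve. That field is nearly abelian over~$K$, so it cannot contain a high root of~$\ve$.

\medskip
{\bf Irreducibility.} McMullen~\cite{McM05} determined the components of $W_D$ by a combinatorial study of flat surfaces. At the end of \cite[\S12]{MZ}, M\"oller and Zagier ask for a proof by Hilbert modular forms. The invariant $r$ provides one. It equals~$1$ for a theta derivative, it is positive on each component, and on a suitable component it is an integer.
\begin{itemize}
\item For fundamental $D$, the vanishing locus of the theta derivatives has two components if $D\equiv1\pmod 8$ and one otherwise (Theorem~\ref{thm:irr}).
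\end{itemize}
Here the statement is McMullen's and only the proof is new. We do not treat non-fundamental discriminants.

\medskip
{\bf Earlier work.} The unit $\ve$ and the number $\zeta_K(-1)$ appear together in the Kummer extensions in the cohomology of Hilbert modular surfaces studied by Caspar~\cite{Ca}, following Harder, and by Davidescu and Scholl~\cite{DS}. The product formula can be regarded as the counterpart of these extensions for an individual curve. We prove it directly, by the Hecke operator method of Manin and Drinfeld~\cite{Dr}. The fields of definition of divisor classes are known from \cite{HLR} and~\cite{MR}. Finiteness results for groups with a modular embedding and bounded covolume are proved in~\cite{BCDT}, but to our knowledge neither the divisibility nor the sharp growth in $D$ has been observed. The idea of proving connectedness by a divisibility property of the degrees of components was used, in a different setting, by Chen~\cite{Ch}.

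\part*{Part I: A product formula at the cusps}

We attach two invariants to a curve on a Hilbert modular surface. The first is an integral over the whole curve, and the second depends only on the branches of the curve at one cusp. We compare them for the divisor of a modular form, and reduce the general case to this one. Our reference for standard facts on Hilbert modular surfaces is~\cite{vG}.

\section{Two invariants of a curve}

For a fractional ideal $\fb$ put
$$\La=\SL(\fb\oplus\OO)=\begin{pmatrix}\OO&\fb\\ \fb^{-1}&\OO\end{pmatrix}\cap\SL(2,K),\qquad X=\HH^2/\La,$$
and let $\La(n)$ be the principal congruence subgroup of level~$n$. We use the area forms $\mu_j=dx_j\,dy_j/y_j^2$ on the two factors, so that $\vol(X)=8\pi^2\zeta_K(-1)$. We write $\e(x)=e^{2\pi ix}$ and $q^\nu=\e(\nu z_1+\nu^\s z_2)$ for $\nu\in K$.

By a {\em cycle} we mean a divisor $C$ on $\HH^2$ that is the pullback of an algebraic divisor on $\HH^2/\La'$ for some congruence subgroup $\La'\subset\SL(2,K)$. The group $\GL^+(2,K)$ of matrices with totally positive determinant acts on cycles.

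\subsection{The weight difference}
We define the {\em weight difference} of a cycle by
\begin{equation}\label{eq:r}
r(C)=\frac{4\pi}{\vol(\HH^2/\La')}\int_{C/\La'}(\mu_1-\mu_2)\,.
\end{equation}
It is additive in $C$, independent of $\La'$, and invariant under $\GL^+(2,K)$. If $F$ is a meromorphic modular form of weight $(k_1,k_2)$, then the integrals of $\mu_1$ and $\mu_2$ over its divisor are $k_2\vol/4\pi$ and $k_1\vol/4\pi$ (see \cite[Ch.~IV]{vG}, \cite[\S2]{Ba}). Hence
\begin{equation}\label{eq:rF}
r(\dv F)=k_2-k_1\,,
\end{equation}
which accounts for the name. A general cycle is not the divisor of a modular form, even up to multiples.

\subsection{The boundary product}
Let $C$ be invariant under $\La'$. Choose a unit $u>1$ with $\diag(u,u^{-1})\in\La'$, and a lattice $M\subset K$ with $u^2M=M$ whose translations lie in~$\La'$. Let $\Delta\in\Q_{>0}\sqrt D$ be the covolume of $M$ in $\R^2$. The map $\al\mapsto\nu_\al=\al^\s/\Delta$ identifies $M$ with its trace dual~$M^\vee$. If $\al$ is totally positive, then
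$$\tr(\al\nu_\al)=0\qquad\text{and}\qquad\nu_\al>0>\nu_\al^\s\,.$$

A smooth $u^2$-invariant fan adds to $\HH^2/M$ an infinite chain of rational curves~$E_\al$, indexed by the primitive generators $\al\in M$ of its rays (\cite[\S11.1]{MZ}). The function $Y_\al=q^{\nu_\al}$ identifies $E_\al$, minus its two corners, with~$\C^*$. After subdividing the fan we may assume that the closure $\overline C$ of $C/M$ passes through no corner. We then put
$$Q_\al(C;Y)=\prod_{x\in E_\al}\bigl(Y-Y_\al(x)\bigr)^{(\overline C\cdot E_\al)_x},\qquad
\Pi_u(C)=\prod_{\al\bmod u^2}Q_\al(C;0)\ \in\ \C^*.$$
Further subdivision only adds factors equal to~$1$. Clearly $\Pi_u(C+C')=\Pi_u(C)\Pi_u(C')$ and $\Pi_{u^j}=\Pi_u^{\,j}$.

\begin{Lemma}\label{lem:inv}
The number $\Pi_u(C)$ does not depend on $M$. If $C'$ is the pullback of $C$ under $z\mapsto az+b$, with $a,b\in K$ and $a$ totally positive, and if $u$ is admissible for both cycles, then $\Pi_u(C')/\Pi_u(C)$ is a root of unity.
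\end{Lemma}
\begin{proof}
Let $M'\subset M$, and let $\al'\in M'$ be the primitive vector on the ray of~$\al$. Then $Y_\al=Y_{\al'}^d$ for some integer $d\ge1$. Pulling back local equations of $\overline C$ gives $Q_{\al'}(C;Y)=Q_\al(C;Y^d)$, so the value at $0$ is unchanged. Multiplication by $a$ identifies $\HH^2/a^{-1}M$ with $\HH^2/M$ and respects the coordinates~$Y_\al$. Translation by $b$ multiplies $Y_\al$ by the root of unity $\e(\tr(b\nu_\al))$.
\end{proof}

\begin{Lemma}\label{lem:form}
Let $F\neq0$ be a meromorphic modular form of weight $(k_1,k_2)\in\Z^2$ for $\La'$, with a character $\psi$ of finite order. Then
$$\Pi_u(\dv F)=\psi\bigl(\diag(u,u^{-1})\bigr)\,N(u)^{k_2}\,u^{k_2-k_1}.$$
\end{Lemma}
\begin{proof}
Call the right-hand side $\kappa$, so that $F(u^2z)=\kappa F(z)$. Writing $F$ as a quotient, we may assume that it is holomorphic. After shrinking $M$ we have $F=\sum_{\nu\in M^\vee}a_\nu q^\nu$, with $a_\nu=\kappa\,a_{u^2\nu}$. If $a_0\ne0$, then $\kappa=1$ and the divisor misses the boundary, so the claim holds.

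Otherwise all the exponents are totally positive. Consider the Newton polygon, that is, the convex hull of the quadrants $(\nu,\nu^\s)+\R_{\ge0}^2$ with $a_\nu\ne0$. Number its vertices $\nu_j$ ($j\in\Z$) by increasing first coordinate. Then $u^2\nu_j=\nu_{j+l}$ for some $l\ge1$. We have $\nu_{j+1}-\nu_j=n\nu_\al$, where $n\ge1$ and $\al\in M$ is the primitive inner normal of the edge.

Take a fan containing all these normals. At each corner $F$ is a monomial times a unit. Along $E_\al$ the leading part of $F$ consists of the terms with $\tr(\al\nu)$ minimal. This is a monomial if $\al$ is not the normal of an edge, and otherwise it is
\begin{equation}\label{eq:edge}
q^{\nu_j}\bigl(a_{\nu_j}+\dots+a_{\nu_{j+1}}Y_\al^n\bigr).
\end{equation}
Thus $Q_\al$ is the polynomial in parentheses divided by its leading coefficient, and $Q_\al(\dv F;0)=a_{\nu_j}/a_{\nu_{j+1}}$. The product over one period telescopes to $a_{\nu_0}/a_{u^2\nu_0}=\kappa$.
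\end{proof}

\section{The product formula}

We need the following facts about $X(n)=\HH^2/\La(n)$ for $n\ge3$ (\cite[Ch.~IV, VI, XI]{vG}). A smooth compactification has first Betti number~$0$. Hence the divisor class group of $X(n)$, tensored with~$\Q$, injects into the image $H^2_!$ of the cohomology of the compactification in $H^2(X(n))$. The space $H^2_!\otimes\C$ is the direct sum of the cuspidal cohomology and of the span of $\mu_1$ and $\mu_2$, which is also the span of the Chern classes of the two automorphic line bundles. The Hecke operator at a prime of norm $N$ not dividing the level has eigenvalue $N+1$ on $\mu_1$ and $\mu_2$, and eigenvalues of smaller absolute value on the cuspidal part.

\begin{Thm}\label{thm:prod}
For every cycle $C$ the number $r(C)$ is rational, and
$$\Pi_u(C)=(\text{\rm root of unity})\cdot u^{\,r(C)}.$$
\end{Thm}
\begin{proof}
Choose $n\ge3$ with $\La(n)\subset\La'$. We are free to replace $u$ by a power. Let $\varpi\equiv1\pmod n$ be a totally positive prime element of $\OO$, of norm~$N$. The associated Hecke operator $T$ sends a $\La(n)$-invariant cycle to the sum of its pullbacks under the $N+1$ maps
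$$z\mapsto\varpi z,\qquad z\mapsto(z+b)/\varpi\quad(b\in n\fb/\varpi n\fb).$$
Therefore $r(TC)=(N+1)\,r(C)$. By Lemma~\ref{lem:inv}, $\Pi_u(TC)=\Pi_u(C)^{N+1}$ up to a root of unity.

By the facts just recalled there is a polynomial $P\in\Z[x]$ with $P(N+1)\ne0$ such that $P(T)$ kills the cuspidal cohomology. The class of $P(T)C$ is then a rational combination of the automorphic line bundles. Multiplying $P$ by a positive integer, we obtain $P(T)C=\dv F$ for a meromorphic modular form $F$ of some weight $(k_1,k_2)$. Now \eqref{eq:rF} gives $P(N+1)\,r(C)=k_2-k_1$, and Lemma~\ref{lem:form} gives $\Pi_u(C)^{P(N+1)}=u^{k_2-k_1}$ up to a root of unity.
\end{proof}

Any cusp can be moved to $\infty$ by an element of $\SL(2,K)$. The theorem therefore holds at every cusp, and the exponent $r(C)$ is always the same.

Now let $(\G,\varphi)$ be a modular embedding over~$K$. The group $\G$ stabilizes an $\OO$-lattice in $K^2$, and every such lattice is $\GL^+(2,K)$-equivalent to some $\fb\oplus\OO$. After a conjugation we may thus assume that $\G\subset\La$. The map $z\mapsto(z,\varphi(z))$ induces a finite algebraic map $\HH/\G\to X$. Let $C_\G$ be its image, counted with the degree of the map. The integrals of $\mu_1$ and $\mu_2$ over $\HH/\G$ are $2\pi|\chi(\G)|$ and $2\pi\lambda_2|\chi(\G)|$, so
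\begin{equation}\label{eq:rGamma}
r(C_\G)=\frac{(1-\lambda_2)\,|\chi(\G)|}{\zeta_K(-1)}\,.
\end{equation}

Let $c$ be a cusp of $\G$ above the cusp $\infty$ of $X$, and move it to $\infty$ by an element of~$\La$. By \cite[Prop.~1.1]{MZ} its width $\al_c\in\fb$ is totally positive, and
$$\varphi(z)=\frac{\al_c^\s}{\al_c}\,z+B_0(c)+\sum_{n\ge1}B_n(c)\,\e(nz/\al_c)\,.$$
We put $S_c=\e\bigl(-\al_cB_0(c)/\Delta\bigr)$, where $\Delta=N(\fb)\sqrt D$.

\begin{Cor}\label{cor:cusps}
The product of the $S_c$ over the cusps of $\G$ above $\infty$ is a root of unity times $\ve^{\,r(C_\G)}$. In particular,
$$(1-\lambda_2)\,|\chi(\G)|=\frac{2\pi\,\zeta_K(-1)}{\Delta\,\log\ve}\ \sum_c\al_c\,\Im B_0(c)\,.$$
\end{Cor}
\begin{proof}
The stabilizer of $\infty$ in $\La$ acts by $z\mapsto\ve^{2j}z+b$ with $b\in\fb$, so we take $M=\fb$ and $u=\ve$. Write $\al_c=n\al$ with $\al\in\fb$ primitive. The branch belonging to $c$ has the local parameter $\e(z/\al_c)$. It meets $E_\al$ with multiplicity $n$ at the point $Y_\al=\e(-\al B_0(c)/\Delta)$, and so contributes $\pm S_c$ to $\Pi_\ve(C_\G)$. The second statement follows by taking absolute values.
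\end{proof}

So the Lyapunov exponent can be read off from the Euler characteristic and the leading Fourier coefficients of $\varphi$. If $\lambda_2<1$, then the sum is not empty and the curve passes through every cusp of~$X$. This last fact is known, in a stronger form, from McMullen's theory of heights~\cite{McM22}.

\part*{Part II: Divisibility by the zeta value}

The proof of Theorem~\ref{thm:prod} gives no useful bound for the denominator of $r(C)$, because $P$ depends on the surface. We obtain an absolute bound by finding a field that contains~$\Pi_\ve(C)$.

\section{Fields of definition}

We use the algebraic theory of Hilbert modular forms (\cite{Ra}, \cite{Sh}, \cite[Ch.~X]{vG}). The surface $X$ and its toroidal compactifications are defined over $\Q$, and so are the curves $E_\al$ and the coordinates $Y_\al$ at the cusp~$\infty$. Over $\Q^{\rm ab}$ this model is compatible with Shimura's canonical models. A modular form for $\La$ of any weight $(k_1,k_2)$ with Fourier coefficients in $K$ is defined over~$K$. In particular, for a divisor $C$ on $X$ and $\tau\in\Aut(\C)$ we have
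\begin{equation}\label{eq:galois}
Q_\al(\tau C;Y)=\tau\bigl(Q_\al(C;Y)\bigr),\qquad\Pi_\ve(\tau C)=\tau\bigl(\Pi_\ve(C)\bigr).
\end{equation}
We will often use that, for rational $t$, the real number $\ve^t$ lies in $K$ only if $t\in\Z$. Together with Theorem~\ref{thm:prod} and~\eqref{eq:galois} this settles the simplest case.

\begin{Prop}\label{prop:K}
If a divisor $C$ on $X$ is defined over $K$, then $r(C)\in\Z$.\qed
\end{Prop}

Let $k$ be the compositum of all quadratic extensions of $K$, and let $\Omega$ be the maximal abelian extension of~$k$. The next statement is a weak form of results in \cite{HLR} and~\cite{MR}. We recall how it follows from the structure of the \'etale cohomology.

\begin{Prop}\label{prop:classes}
If $C$ is a divisor on $X$ and $\tau\in\Aut(\C/\Omega)$, then a non-zero multiple of $\tau C-C$ is principal.
\end{Prop}
\begin{proof}
Over $\Q^{\rm ab}\subset\Omega$, the surface $X$ is covered by a component of a smooth Shimura surface $S$ for $\GL(2)$ over~$K$. The rational divisor classes of $X$ inject into $H^2_!(S,\overline\Q_\ell(1))$. The absolute Galois group $G_K$ acts on the span of the divisor classes of $S$ through a finite quotient, hence semisimply. It therefore suffices to show that $G_\Omega$ acts trivially on every irreducible constituent of $H^2_!(S,\overline\Q_\ell(1))$ with finite image.

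On the span of the classes of the automorphic line bundles on the components of $S$, the action of $G_K$ is abelian. By Brylinski and Labesse~\cite{BL}, the semisimplification of the remaining part is a sum of representations $\rho\otimes\rho^\s\otimes\delta$. Here $\rho$ is the two-dimensional representation of $G_K$ attached to a cuspidal Hilbert eigenform of weight~$2$, $\rho^\s$ is its conjugate by a lift of~$\s$, and $\delta$ is a character. The representation $\rho$ is irreducible and has infinite projective image (see~\cite{Ta}). So either it stays irreducible on all open subgroups, or it is induced from a quadratic extension $L$ of~$K$.

In the first case, Schur's lemma shows that the invariants of any open subgroup in $\rho\otimes\rho^\s\otimes\delta$ have dimension at most~$1$. A constituent with finite image is then a character. In the second case the whole representation is abelian over $LL^\s\subset k$.
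\end{proof}

Theorem~\ref{thm:prod} was proved only up to roots of unity. These matter in Kummer theory, so we must control the effect of torsion classes exactly.

\begin{Lemma}\label{lem:torsion}
If a non-zero multiple of a divisor $C$ on $X$ is principal, then $\Pi_\ve(C)=\pm1$.
\end{Lemma}
\begin{proof}
Let $nC=\dv f$. Since $\HH^2$ is simply connected, $f$ has a meromorphic $n$th root on $\HH^2$. This root has divisor $C$ and transforms under $\La$ by a character $\psi$ of finite order. By Lemma~\ref{lem:form}, $\Pi_\ve(C)=\psi(\diag(\ve,\ve^{-1}))$. By Serre's theorem~\cite{Se} every subgroup of finite index in $\La$ is a congruence subgroup, so $\psi$ factors through some $\La/\La(m)\cong\SL(2,\OO/m\OO)$. In this group $\diag(\ve,\ve^{-1})$ is conjugate to its inverse.
\end{proof}

Let $w$ be the number of roots of unity in~$k$. It is the largest integer for which ${\rm Gal}(K(\e(1/w))/K)$ is killed by~$2$. Thus $w=24$, except for $D=5$ and $D=8$.

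\begin{Lemma}\label{lem:kummer}
If $t\in\Q$ and $\ve^t\in\Omega$, then $2wt\in\Z$.
\end{Lemma}
\begin{proof}
Put $x=\ve^t$. For $\tau\in{\rm Gal}(\Omega/k)$ the quotient $c(\tau)=\tau(x)/x$ is a root of unity. Suppose that $\tau'\in{\rm Gal}(\Omega/k)$ fixes all roots of unity. The equation $\tau\tau'(x)=\tau'\tau(x)$ says that $\tau$ fixes $c(\tau')$. This holds for all $\tau$, so $c(\tau')\in k$ and $c(\tau')^w=1$. Hence $x^w$ lies in $k\,\Q^{\rm ab}$, which is abelian over~$K$.

It follows that the real field $K(x^w)$ is normal over~$K$. The conjugates of $x^w$ over $K$ are therefore real. They differ from $x^w$ by roots of unity, so they equal $\pm x^w$. Thus $\ve^{2wt}\in K$.
\end{proof}

\section{Degrees of curves and volumes of Fuchsian groups}

\begin{Thm}\label{thm:div}
Let $K$ be any real quadratic field, $\fb$ any fractional ideal, and $C$ any algebraic curve on $X=\HH^2/\SL(\fb\oplus\OO)$. Then $96\,r(C)\in\Z$. Equivalently,
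$$\frac1{2\pi}\int_C\mu_1\ -\ \frac1{2\pi}\int_C\mu_2\ \ \in\ \ \frac{\zeta_K(-1)}{96}\,\Z\,.$$
\end{Thm}
\begin{proof}
Let $\tau\in\Aut(\C/\Omega)$. By \eqref{eq:galois}, Proposition~\ref{prop:classes} and Lemma~\ref{lem:torsion},
$$\tau\bigl(\Pi_\ve(C)\bigr)\big/\,\Pi_\ve(C)=\Pi_\ve(\tau C-C)=\pm1\,.$$
Hence $\Pi_\ve(C)^2\in\Omega$. As $\Omega$ contains all roots of unity, Theorem~\ref{thm:prod} gives $\ve^{2r(C)}\in\Omega$. Lemma~\ref{lem:kummer} now gives $4w\,r(C)\in\Z$, which proves the theorem if $D\ne5,8$.

In the two remaining cases the narrow class number is~$1$, the surface $X$ is rational and $N(\ve)=-1$, so $X$ has no cuspidal cohomology. Its rational divisor classes are then spanned by the automorphic line bundles, which are defined over~$K$. The argument above applies with $K$ in place of $\Omega$ and gives $\Pi_\ve(C)^2\in K$. Taking absolute values, we find $2r(C)\in\Z$.
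\end{proof}

Applying this to $C_\G$ and using~\eqref{eq:rGamma}, we obtain our main result.

\begin{Thm}\label{thm:main}
For every modular embedding $(\G,\varphi)$ over $K$, the number
$$\frac{(1-\lambda_2)\,|\chi(\G)|}{\zeta_K(-1)}$$
lies in $\frac1{96}\Z$. It is an integer if the image of $\HH/\G$ in $X$ is defined over~$K$.\qed
\end{Thm}

\begin{Cor}\label{cor:size}
A non-arithmetic Fuchsian group with a modular embedding over $K$ satisfies
$$|\chi(\G)|\ \ge\ \frac{\zeta_K(-1)}{96\,(1-\lambda_2)}\ >\ \frac{D^{3/2}}{34560}\,.$$
For every $K$ there is such a group with $|\chi(\G)|\le9\,\zeta_K(-1)<D^{3/2}/16$.
\end{Cor}
\begin{proof}
Since $0<\lambda_2<1$, the number in Theorem~\ref{thm:main} is positive, hence at least $1/96$. The functional equation gives $\zeta_K(-1)=D^{3/2}\zeta_K(2)/4\pi^4$, and the Euler product gives $\zeta(4)<\zeta_K(2)<\zeta(2)^2$. Thus $D^{3/2}/360<\zeta_K(-1)<D^{3/2}/144$. For the last statement take a component of $W_D$ and use~\cite{Ba}.
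\end{proof}

{\bf Remarks. i)} If $\G$ is torsion-free, then the Gauss--Bonnet formula for the metric pulled back by $\varphi$ shows that $(1-\lambda_2)|\chi(\G)|$ is the number of zeros of $\varphi'$ on $\HH/\G$. For instance, $\zeta_K(-1)=11/6$ for $K=\Q(\sqrt{61})$. Over this field the number of critical points is therefore always divisible by~$11$.

{\bf ii)} The phenomenon is special to quadratic fields. The Hecke triangle groups have modular embeddings~\cite{CW} and bounded covolume, although the numbers $|\zeta_K(-1)|$ for their trace fields are unbounded.

\part*{Part III: The components of the theta derivative locus}

From now on $\fb=\OO^\vee$, so that $X$ is the surface $X_D$ of~\cite{MZ}, with $M=\OO^\vee$ and $M^\vee=\OO$. We take $W_D$ to be, by definition, the divisor of the product $\Dth$ of the six odd theta derivatives. No flat geometry will be used. From \cite{MZ} we need the following four facts.
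\begin{itemize}
\item[(a)] Each theta derivative is a modular form of weight $(\frac12,\frac32)$ with a multiplier of finite order. The group $\La$ permutes their divisors as it permutes the odd characteristics, and $\Dth$ is modular for~$\La$ (\S9).
\item[(b)] Suppose that a positive definite form on a lattice $L$ of rank two has more than one pair $\pm v$ of minimal vectors in some non-zero coset of~$2L$. Then it is diagonal in a basis $\om_1,\om_2$ of $L$, the coset is that of $\om_1+\om_2$, and the minimal vectors are $\pm\om_1\pm\om_2$. No other coset has this property (Prop.~10.3).
\item[(c)] At the other cusps $\Dth$ has an expansion of the same shape as at $\infty$, with $\OO$ replaced by a fractional ideal (Lemma~10.5).
\item[(d)] The curve $W_D$ does not meet the zero locus of the product of the ten even theta constants, which is a form of weight $(5,5)$ (Theorem~12.2).
\end{itemize}

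\section{Theta derivatives at the boundary}

An odd characteristic is a pair $m=(\xi,\psi)$, where $\xi\in\OO/2\OO$ and $\psi$ is a character of $\OO/2\OO$ with $\psi(\xi)=-1$. There are two of these above each of the three non-zero cosets~$\xi$. After choosing a representative of $\xi$, the corresponding theta derivative is a constant times
$$\Theta_m=\sum_{v\in\xi+2\OO}\psi\Bigl(\frac{v-\xi}2\Bigr)\,v^\s\,q^{v^2/8},$$
where $v$ and $-v$ contribute equally. The coefficients lie in $K$, so $W_D$ is defined over~$K$. The cycle $Z_m=\dv\Theta_m$ is invariant under $\La(2)$, and \eqref{eq:rF}, applied to a power of $\Theta_m$, gives
\begin{equation}\label{eq:one}
r(Z_m)=1\,.
\end{equation}
For $\La(2)$-invariant cycles we use the lattice $2M$, whose boundary coordinates are $U=Y_\al^{1/2}$. We keep the index $\al\in M$ for the rays.

\begin{Lemma}\label{lem:orbits}
If $D\equiv1\pmod8$, then $\La$ has two orbits of length three on the odd characteristics. Otherwise it acts transitively.
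\end{Lemma}
\begin{proof}
The action factors through $\SL(2,\OO/2\OO)\subset{\rm Sp}(4,\F_2)\cong S_6$. If $2$ splits, this group is $\SL(2,\F_2)^2$. An odd characteristic is then a pair of genus one characteristics, one odd and one even, and each factor permutes its three even characteristics transitively.

In the other cases we use that the $15$ non-zero vectors of $(\OO/2\OO)^2$ correspond to the unordered pairs of odd characteristics. The primitive vectors form an orbit of length $15$ if $2$ is inert and of length $12$ if $2$ is ramified. But the orbits on pairs of an intransitive subgroup of $S_6$ have length at most~$10$.
\end{proof}

Let $\al\in M$ be primitive and totally positive. By (b) and~\eqref{eq:edge}, all the polynomials $Q_\al(Z_m;U)$ equal $1$ unless the form $\tr(\al v^2)$ is diagonal in a basis $\om_1,\om_2$ of~$\OO$. Suppose that it is, and choose the signs so that $\om_1\om_2>0$. Since $\tr(\al\om_1\om_2)=0$, we can define an integer $g\ge1$ and an element $s\in K$ by
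\begin{equation}\label{eq:gs}
\om_1\om_2=g\,\nu_\al,\qquad s=\Bigl(\frac{\om_1-\om_2}{\om_1+\om_2}\Bigr)^{\!\s}.
\end{equation}
We have $|s|>1$, because $(\om_1\om_2)^\s<0$. For the two characteristics above $\xi=\om_1+\om_2$, the two leading exponents of $\Theta_m$ differ by $g\nu_\al/2$. The relative sign of the two terms is $\psi(\om_2)$, which takes both values. The corresponding polynomials are therefore
\begin{equation}\label{eq:binomial}
Q_\al(Z_m;U)=U^g\pm s,\qquad\text{so that}\qquad Q_\al(W_D;Y)=Y^g-s^2,
\end{equation}
the other four characteristics contributing~$1$. This is the cusp calculation of \cite[\S10.2]{MZ}. Note the square, which comes from the product of the two characteristics. All the roots are simple, so exactly one branch of $W_D$ passes through each of them.

For an irreducible component $B$ of $W_D$, let $B_m$ be the sum of those irreducible curves in $\HH^2$ that lie above $B$ and are contained in~$Z_m$. This is a $\La(2)$-invariant cycle.

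\begin{Lemma}\label{lem:positive}
The characteristics $m$ with $B_m\ne0$ form one $\La$-orbit, and $r(B_m)>0$ for each of them. For every $m$ we have $\sum_Br(B_m)=1$.
\end{Lemma}
\begin{proof}
All roots in \eqref{eq:binomial} have absolute value greater than~$1$. By (c) the same is true at the other cusps. So Theorem~\ref{thm:prod} gives $r(B)>0$, provided that $B$ passes through at least one cusp. If it did not, it would be a compact curve in $X$. A form of positive parallel weight has a zero on every compact curve, and this would contradict~(d).

Now Theorem~\ref{thm:prod} at $\infty$ shows that $B$ has a branch there. Since the roots are simple, $B$ has multiplicity one in $W_D$. Thus each irreducible curve above $B$ lies in exactly one~$Z_m$. These curves are permuted transitively by $\La$, so the non-zero $B_m$ are translates of one another and have sum~$B$. This gives the first statement. The second follows from $\sum_BB_m=Z_m$ and~\eqref{eq:one}.
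\end{proof}

When $2$ is inert we will need one more property of the binomials. Its proof uses that $D$ is fundamental.

\begin{Lemma}\label{lem:binomial}
If $g$ is odd, then $Y^g-s^2$ is irreducible over $K$.
\end{Lemma}
\begin{proof}
Otherwise, by the usual criterion for binomials, $s=t^p$ for some $t\in K$ and some prime $p\mid g$. The norm form in the basis $\om_1,\om_2$ has discriminant $D$, and the product of its outer coefficients is $g^2N(\nu_\al)<0$. Hence $D\ge4g^2\ge36$. The elements $\om_1\pm\om_2$ span a sublattice of index $2$ in $\OO$, so $s$ is irrational and is a root of an integral quadratic polynomial of discriminant~$4D$.

Let $a_0T^2+a_1T+a_2$ be the primitive minimal polynomial of $t$, and put $x=a_0t$ and $y=a_0t^\s$. Then $(x-y)^2\ge D$. The number $s$ is a root of
$$a_0^p\,T^2-(x^p+y^p)\,T+a_2^p\,.$$
This polynomial is primitive, because $x^p+y^p\equiv(-a_1)^p\pmod{a_0a_2}$. Its discriminant is therefore at most $4D$. On the other hand it equals
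$$(x^p-y^p)^2\ \ge\ 4\Bigl(\frac{x-y}2\Bigr)^{2p}\ \ge\ \frac{D^3}{16}\,.$$
Hence $D\le8$, a contradiction.
\end{proof}

\section{Counting the components}

\begin{Prop}\label{prop:integer}
Let $A$ be a component of $W_D$ defined over $K$. If $A_m\ne0$, then $A_m=Z_m$.
\end{Prop}
\begin{proof}
By Lemma~\ref{lem:positive} it suffices to prove that $r=r(A_m)$ is an integer, and we may choose $m$ freely in its orbit. Each boundary point lies on only one branch, so
$$Q_\al(A_m;U)=\gcd\bigl(Q_\al(A;U^2),\,Q_\al(Z_m;U)\bigr),$$
where $Q_\al(A;Y)$ is formed with the lattice~$M$. By \eqref{eq:galois} and~\eqref{eq:binomial} this polynomial has coefficients in~$K$. There are three cases.

\smallskip
{\em Case 1: $\ve\equiv1\pmod{2\OO}$.} This is always so if $D\equiv1\pmod8$. We have $\diag(\ve,\ve^{-1})\in\La(2)$, and Theorem~\ref{thm:prod} gives $\ve^r=|\Pi_\ve(A_m)|\in K$.

\smallskip
{\em Case 2: $D$ is even.} By Lemma~\ref{lem:orbits} we may take for $\xi$ the non-zero nilpotent element of $\OO/2\OO$. It is fixed by $\ve$, so $z\mapsto\ve^2z$ permutes the two cycles $Z_m$ above~$\xi$. Translation by $b\in\OO^\vee$ multiplies the term of $\Theta_m$ with $v=\xi+2x$ by a constant times $(-1)^{\tr(b(\xi x+x^2))}$. Since $1+\xi\notin2\OO$, this character of $x$ is non-trivial for suitable $b$, and then the translation interchanges the two cycles.

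Consequently some map $z\mapsto\ve^2z+b$ in $\La$ preserves $Z_m$, and hence~$A_m$. Translations change the boundary coordinates only by roots of unity, so $|Q_\al(A_m;0)|$ is invariant under $\al\mapsto\ve^2\al$. Apply Theorem~\ref{thm:prod} with $u=\ve^2\equiv1\pmod{2\OO}$ and take the square root. We get
$$\ve^r=\prod_{\al\bmod\ve^2}|Q_\al(A_m;0)|\ \in\ K\,.$$

\smallskip
{\em Case 3: $D\equiv5\pmod8$ and $\ve\not\equiv1\pmod{2\OO}$.} Now $\OO/2\OO=\F_4$, and $\ve$ has order $3$ in this field. In \eqref{eq:gs} the product $\om_1\om_2$ is non-zero modulo~$2$, so $g$ is odd. By Lemma~\ref{lem:binomial}, $Q_\al(A;Y)$ is either $1$ or $Y^g-s^2$. Hence $Q_\al(A_m;0)$ is either $1$ or~$\pm s$. The numerator and denominator of $s$ in~\eqref{eq:gs} are congruent and non-zero modulo~$2$, so $s\equiv1\pmod2$. Theorem~\ref{thm:prod} with $u=\ve^3$ now shows that $\ve^{3r}$ is an element of $K$ congruent to $1$ modulo~$2$. Thus $3r$ is an integer divisible by~$3$.
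\end{proof}

\begin{Thm}\label{thm:irr}
Let $D$ be a fundamental discriminant. Then $W_D$ is irreducible if $D\not\equiv1\pmod8$, and has exactly two components if $D\equiv1\pmod8$.
\end{Thm}
\begin{proof}
Put $\om=\sqrt D/2$ if $D$ is even and $\om=(\sqrt D\pm1)/2$ if $D$ is odd. Then $1,\om$ is a basis of $\OO$ and $\om>0>\om^\s$. Hence $\om=\nu_\al$ for a primitive totally positive $\al\in M$. For this $\al$ we are in the situation of~\eqref{eq:gs}, with $(\om_1,\om_2)=(1,\om)$ and $g=1$. So exactly one branch of $W_D$ meets~$E_\al$. The component $A$ containing this branch is fixed by $\Aut(\C/K)$, and $A_m\ne0$ for both characteristics above $\xi=1+\om$. By Proposition~\ref{prop:integer} the preimage of $A$ is the sum of the $Z_m$ over a whole orbit.

If $D\not\equiv1\pmod8$ there is only one orbit, and $A=W_D$. If $D\equiv1\pmod8$, the two choices of $\om$ give different cosets~$\xi$. The four characteristics above these cosets do not fit into an orbit of length three. So we obtain two components, one for each orbit, and together they make up~$W_D$.
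\end{proof}

{\bf The example $D=17$.} Here $\ve=4+\sqrt{17}$ and $\zeta_K(-1)=1/3$. For the five boundary curves listed in \cite[\S11.7]{MZ}, the values of $|s|$ are
$$\frac{5+\sqrt{17}}4,\quad\frac{3+\sqrt{17}}2,\qquad\frac{5+\sqrt{17}}2,\quad\frac{3+\sqrt{17}}4,\qquad4+\sqrt{17},$$
with $g=1$ in the first four cases and $g=2$ in the last. The first two numbers have product $\ve$, and so do the next two. The six constants $S_c$ are the squares of the first four numbers, together with $\pm\ve$. Their product is $-\ve^6$, in agreement with the weight $(3,9)$ of~$\Dth$. They fall into two triples with product $\pm\ve^3$. This matches the data for the component computed in \cite[\S6]{MZ}, which has three cusps, $\chi=-3/2$ and $\lambda_2=1/3$:
$$r=\frac{(1-\frac13)\cdot\frac32}{1/3}=3\,.$$

\medskip
{\bf Open problem.} We know no curve on a surface $\HH^2/\SL(\fb\oplus\OO)$ whose weight difference is not an integer. Can the number $96$ in Theorem~\ref{thm:div} be replaced by~$1$?

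\end{document}
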